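\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defini}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\hb}{\mathsf b}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\End}{End}
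\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE The $1/N$ expansion of the Chern--Simons\\[2mm] perturbation series of a closed hyperbolic 3-manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip5mm

\begin{abstract}
We study the $\Theta$-invariant and all higher loop invariants of a closed hyperbolic 3-manifold at the flat $PGL_N(\CC)$-connection given by its holonomy. After one explicit 2-loop term is removed, the perturbation series has a complete asymptotic expansion in $1/N$ that starts at $N^{-3}$. At each order of this expansion the sum over all loop orders converges, and it is a rational function of the coupling constant. These rational functions satisfy a modular functional equation, and the first of them is invariant under $\hbar\mapsto-4\pi^2/\hbar$. The explicit term shows that the $\Theta$-invariants determine the volume and the $\eta$-invariant. In particular, the large $N$ conjecture of Gang, Kim and Lee holds for closed manifolds.
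\end{abstract}

\section{Introduction}
The Chern--Simons perturbation theory of Kontsevich \cite{Kon} and Axelrod--Singer \cite{AS} attaches a formal series $Z=\sum_{n\ge1}z_n\hbar^n$ to a closed framed 3-manifold with an acyclic flat connection. The coefficient $z_n$ is a sum of configuration space integrals over trivalent graphs with $n+1$ loops. Bott and Cattaneo \cite{BC1}, \cite{BC2} gave a topological construction of these numbers. Cattaneo and Shimizu \cite{CS} completed it for the first one, the $\Theta$-invariant, and Kodani and Liu \cite{KL} for the others. These papers establish that the invariants exist. We ask what they measure, and whether the series can be summed.

A closed hyperbolic 3-manifold $M$ has a canonical acyclic representation $\rho_N:\pi_1(M)\to PGL_N(\CC)$ for each $N\ge2$. The 1-loop term is the torsion, and M\"uller's theorem \cite{Mu} implies that its logarithm grows like a multiple of $N^3\vol(M)$. Counting faces of ribbon graphs suggests that $z_n$ should grow like $N^{n+2}$. From the holography of M5-branes, Gang, Kim and Lee \cite{GKL1}, \cite{GKL2} conjectured instead that ${\rm Im}\,z_1\sim-N^3\vol(M)/24\pi^2$ and that higher loops do not contribute at order $N^3$. Their evidence beyond one loop is numerical and comes from a state integral model for knot complements. For closed manifolds the prediction is refined in \cite{BCGHR}, where $N^3$ is replaced by $N^3-N$.

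We determine the form of the series to all orders in $1/N$. With $\beta=i\hbar/2\pi$, we prove that
$$Z(M,f,\rho_N)\sim\frac{N^3-N}{24}\cs(M,f)\,\hbar+\frac{\Theta_\infty(M)\,\hbar}{(1+\beta)^2N^3}+\sum_{d\ge4}\frac{R_d(\beta)}{N^d}.$$
Here $\cs(M,f)$ is a complex volume, $\Theta_\infty(M)$ is a constant, and each $R_d$ is a rational function with no finite pole other than $\beta=-1$. The predictions just mentioned concern the first term. The remaining terms sum infinitely many loop orders in closed form.

The proof replaces the usual propagator by one whose singularity is a projector onto a highest weight line. With this propagator, Feynman sums converge even for $N=\infty$. The price is that the Lie bracket at the vertices is deformed. We determine the deformed vertex from a Maurer--Cartan equation and two exact Ward identities.

The Maurer--Cartan formalism on configuration spaces goes back to Kontsevich; see \cite{Mar}, \cite{CW}, \cite{KW}. Our convergence argument resembles the energy argument for gradient graphs \cite{Fu} and the closure condition for coherent states \cite{LS}. The use of an auxiliary matrix factor, and the expectation that two parameters govern the deformation, come from Costello's five-dimensional gauge theory \cite{Cos} and from the algebra $W_\infty$ \cite{GG}.

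Section~2 recalls the invariants and states the theorem. Section~3 reduces the theorem to four propositions. Three of them are proved in Sections~4, 5 and 6. The fourth accounts for the framing and is proved in Section~7.

\subsection*{Orientation convention}
We put the outward normal first and orient products in the written order. Integration along a $k$-dimensional fiber is an operator of degree $-k$ acting from the left. The upper half space $\HH^3$ is oriented by $({\rm Re}\,z,{\rm Im}\,z,\text{height})$. Forms have complex coefficients, and $\Omega$ is the invariant area form of $S^2$ with integral $1$.

\section{The invariants and the main theorem}
\subsection{Configuration spaces}
Let $M$ be a closed oriented 3-manifold, and let $C_m(M)$ be the compactified configuration space of $m$ points \cite{AS}. We have the blow-down map $q:C_2(M)\to M^2$ and the involution $T$ exchanging the two points. The boundary of $C_2(M)$ is the sphere bundle $SM$.

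Let $F_m$ be the compactified space of $m$ points in $\RR^3$ modulo translations and dilations. It has dimension $3m-4$. We orient it so that $\int_{\RR^3}\int_{F_m}$ is $(-1)^m$ times the integral over the face of $C_m(\RR^3)$ where all points collide. The direction from the first point to the second identifies $F_2$ with the oriented sphere $S^2$.

\subsection{The invariants}
On a matrix Lie algebra $\g$ we use the forms $\langle a,b\rangle=\tr(ab)$ and $\Tr(a,b,c)=\langle[a,b],c\rangle$. We identify $a\otimes b$ with the operator $\langle a,\cdot\rangle b$, so the Casimir element $\one$ is the identity. Let $\psi^a$ be odd coordinates on $\g$ for an orthonormal basis. Alternating forms are polynomials in $\psi$; for example $\Tr=\frac16\Tr_{abc}\psi^a\psi^b\psi^c$.

Let $\g=\fsl_N(\CC)$, and let $E$ be the adjoint local system of a representation $\rho:\pi_1(M)\to PGL_N(\CC)$. Assume that $H^*(M;E)=0$. A form is \emph{antisymmetric} if $T^*$, which also exchanges the tensor factors, acts on it by $-1$. A \emph{singular part} is a closed antisymmetric 2-form $\sigma$ on $SM$ with values in $E\otimes E$ and fiber integral $\one$. A \emph{propagator} with singular part $\sigma$ is a closed antisymmetric form $\omega\in\Omega^2(C_2(M);q^*(E\boxtimes E))$ such that
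$$\omega|_{\partial C_2(M)}=\sigma+q^*\xi,\qquad\xi\in\Omega^2(M;E\otimes E).$$

Give the $v$-th point its own variables $\psi_v$, and put $\partial^v_a=\partial/\partial\psi_v^a$. Write $\omega_{vv'}=\omega^{ab}(x_v,x_{v'})\partial_a^v\partial_b^{v'}$ and $\xi_v=\frac12\xi^{ab}(x_v)\partial^v_a\partial^v_b$. For a flat section $\tau$ of $\Lambda^3E^*$ we set
$$Z(\omega,\tau)=\sum_{m\ge1}\frac1{m!}\int_{C_m(M)}\Big[\exp\Big(\sum_{v<v'}\omega_{vv'}+\sum_v\xi_v\Big)\tau(\psi_1)\cdots\tau(\psi_m)\Big]_{\psi=0}^{\rm conn}.$$
The bracket is a sum over trivalent graphs, of which we keep the connected ones. A framing $f$ gives a map $p_f:SM\to S^2$. Let $\lambda$ be a formal variable and put
$$\hbar=\lambda^2,\qquad\beta=\frac{i\hbar}{2\pi}.$$

\begin{defini}
For a propagator $\omega$ with singular part $p_f^*\Omega\,\one$, we put
$$Z(M,f,\rho)=Z(\omega,\lambda\Tr)=\sum_{n\ge1}z_n(M,f,\rho)\,\hbar^n .$$
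\end{defini}

The series depends only on $M$, $\rho$ and the homotopy class of $f$ \cite{BC2}, \cite{CS}, \cite{KL}. The coefficient $z_1$ is $\frac1{12}$ of the theta integral minus $\frac18$ of the dumbbell integral. By \cite{KL}, one can choose $\omega$ so that the latter vanishes, and then $12z_1$ is the $\Theta$-invariant of \cite{BC2}, \cite{CS}. Those papers use the Killing form, which divides $z_n$ by $(2N)^n$.

\subsection{The main theorem}
From now on $M=\Gamma\backslash\HH^3$ is hyperbolic. Let $\rho_N$ be the holonomy followed by the irreducible representation $PSL_2(\CC)\to PGL_N(\CC)$. It is acyclic, since every nontrivial irreducible holomorphic representation of $PSL_2(\CC)$ gives an acyclic local system on $M$ \cite[VII.6.7]{BW}. Put
$$\cs(M,f)=3\eta(M)-{\rm def}(f)-\frac{i}{\pi^2}\vol(M).$$
Here $\eta(M)$ is the signature $\eta$-invariant \cite{APS}, and ${\rm def}(f)=p_1(W,f)-3\Sign W$ for any compact oriented $W$ with $\partial W=M$.

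\begin{theorem}\label{main}
There are rational functions $R_d\in\beta\,\CC[\beta,(1+\beta)^{-1}]$, $d\ge3$, depending only on $M$, with the following properties.
\begin{itemize}
\item[(1)] For all $n\ge1$ and $D\ge2$, the coefficient of $\hbar^n$ in
$$Z(M,f,\rho_N)-\frac{N^3-N}{24}\cs(M,f)\,\hbar-\sum_{d=3}^D\frac{R_d(\beta)}{N^d}$$
is $O(N^{-D-1})$ as $N\to\infty$.
\item[(2)] $R_d\big(-\beta/(1+\beta)\big)=(-1-\beta)^dR_d(\beta)$.
\item[(3)] $R_3=\Theta_\infty(M)\,\hbar/(1+\beta)^2$ for a constant $\Theta_\infty(M)$. In particular $R_3(1/\beta)=R_3(\beta)$.
\end{itemize}
\end{theorem}

The proof begins in Section~3. It exhibits $\Theta_\infty(M)$ as a convergent $\Theta$-invariant with coefficients in the Poisson algebra of $S^2$.

\begin{cor}\label{cor}
As $N\to\infty$,
\begin{align*}
z_1(M,f,\rho_N)&=\tfrac1{24}(N^3-N)\cs(M,f)+\Theta_\infty(M)N^{-3}+O(N^{-4}),\\
z_n(M,f,\rho_N)&=n(2\pi i)^{1-n}\,\Theta_\infty(M)N^{-3}+O(N^{-4})\qquad(n\ge2).
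\end{align*}
Thus the framing independent numbers $z_1+\frac1{24}(N^3-N)\,{\rm def}(f)$ determine $\vol(M)$ and $\eta(M)$.
\end{cor}

Our $z_n$ is the invariant $S_{n+1}$ of \cite{GKL2}, defined by Feynman integrals. So the corollary contains the statements at two or more loops of the conjecture \cite[(3.24)]{GKL2} for closed manifolds.

\begin{remark}
The substitutions $\beta\mapsto-\beta/(1+\beta)$ and $\beta\mapsto1/\beta$ generate a copy of $S_3$ in $PGL_2(\ZZ)$, which acts on $\beta$ as the triality of \cite{GG}. We expect that every $R_d$ is invariant under the second substitution, but we prove this only for $d=3$. We do not evaluate $\Theta_\infty(M)$ for any particular $M$. The estimates in (1) are not claimed to be uniform in $n$.
\end{remark}

\section{Proof of Theorem~\ref{main}}
\subsection{A highest weight singular part}
Let $G=PSL_2(\CC)$ and $K=PSU(2)$. Let $H={\rm diag}(\frac12,-\frac12)$, and let $L_+$, $L_-$ be the upper and lower elementary matrices. We identify $\RR^3$ with the tangent space of $\HH^3$ at the point $o$ fixed by $K$. Then $S^2=K/U(1)$, and each $n\in S^2$ gives a conjugate $H_n$ of $H$, which generates translation in the direction $n$.

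Let $V_j$ be the space of spherical harmonics of degree (or \emph{spin}) $j$, with the bilinear form $\int ab\,\Omega$ and the $L^2$ norm. It is a holomorphic $G$-module, and $\gl_N\cong V_0\oplus\dots\oplus V_{N-1}$. We fix an isometric identification in Section~\ref{sec:eq}. Let $P_j(n)$ be the orthogonal projector onto the line of $V_j$ on which $H_n=j$. Then
\begin{equation}\label{coh}
\|P_j(n)P_j(p)\|=\cos^{2j}\big(\tfrac12\angle(n,p)\big),\qquad(2j+1)\int_{S^2}P_j\,\Omega=\one .
\end{equation}
Let $w_1$ be the antisymmetric 2-form on $S^2$ that equals $(2j+1)P_j(n)\,\Omega$ on $V_j$.

Write $\theta=g^{-1}dg=\theta^0H+\theta^+L_++\theta^-L_-$, so that $d\theta^0=-2\theta^+\theta^-$ and $d\theta^\pm=\mp\theta^0\theta^\pm$. On $K$ we have $\Omega=\theta^+\theta^-/2\pi i$. In the moving frame, a $K$-invariant $\End(V_j)$-valued form on $S^2$ is a polynomial in $\theta^\pm$ with constant coefficients. The same polynomial defines a form on $G/U(1)$, and hence on $SM=\Gamma\backslash G/U(1)$. This operation commutes with $d$ and $T^*$, and we do not distinguish the two forms in the notation. In this way $\Omega\one$ and $w_1$ become singular parts on $M$.

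\subsection{Four propositions}
The first proposition removes the framing.

\begin{prop}\label{pframe}
If $\omega_0$ is a propagator for $\rho_N$ with singular part $\Omega\one$, then
$$Z(M,f,\rho_N)=\tfrac1{24}(N^3-N)\cs(M,f)\,\hbar+Z(\omega_0,\lambda\Tr).$$
\end{prop}

For the others we introduce an auxiliary integer $r\ge1$. We regard $\g=\gl_N\otimes\gl_r$ as the part of spin less than $N$ in $\g_\infty=\bigoplus_{j\ge0}V_j\otimes\gl_r$, and extend multilinear forms on $\g$ by zero. \emph{Invariant} means invariant under $K\times GL_r$.

A multilinear form on $\g_\infty$ is \emph{tempered} if, for some $C$, its norm on arguments of spin at most $j$ is at most $C(1+j)^C$. A family of forms is \emph{bounded} if one $C$ works for all of them. We write $X_N=O(N^a)$ if the family $N^{-a}X_N$ is bounded. For Laurent series in $\lambda$, this notation refers to each coefficient separately.

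A sequence $w=(w^{(j)})$ of $\End(V_j\otimes\gl_r)$-valued forms on $S^2$ is \emph{concentrated} if its norms grow polynomially and, for each $\delta>0$,
$$\|w^{(j)}(n)P_j(p)\|+\|P_j(p)w^{(j)}(n)\|=O(j^{-\infty})\quad\text{uniformly for }\angle(n,p)\ge\delta .$$
By \eqref{coh}, $w_1$ is concentrated. Take a connected trivalent graph with $m\ge2$ vertices and no self-loops, possibly with legs. Put fixed concentrated antisymmetric forms on its edges and variable invariant trilinear forms at its vertices, and integrate over $F_m$. We call the resulting multilinear map a \emph{graph operation}.

For an antisymmetric form $w$ on $S^2$ and an odd element $I\in\Lambda\g^*$, put
$$\cM(w,I)=\sum_{m\ge2}\frac1{m!}\int_{F_m}\Big[\exp\Big(\sum_{v<v'}w_{vv'}\Big)I(\psi_1)\cdots I(\psi_m)\Big]_{\psi_1=\dots=\psi_m=\psi}.$$
If $\int w=\one$, the graph with one edge contributes $-\frac12\sum_a(\partial_aI)^2$. So for cubic $I$, the equation $\cM(w,I)=0$ is the Jacobi identity with loop corrections. Finally, put
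\begin{equation}\label{param}
\eps=\frac{\lambda}{\sqrt{N(1+r\beta)}},\qquad\nu=\frac{\lambda}{\sqrt{N^3(1+r\beta)^2-N(1+r\beta+\beta^2)}} .
\end{equation}

\begin{prop}\label{pvertex}
For $N\ge2$ and $r\ge1$ there is an invariant element $\tau=\lambda\Tr+\cdots$ of $\lambda\Lambda^3\g^*[[\lambda^2]]$ with the following properties.
\begin{itemize}
\item[(1)] $\cM(w_1,\tau)=0$.
\item[(2)] Let $u=\Id\otimes A$ with $A\in\fsl_r$, $\tr A^2=1$, and put $e=\eps$. Alternatively, let $u=H\otimes\Id$ and put $e=\sqrt{12/r}\,\nu$. In both cases we have on $\g$
$$\langle u,u\rangle^{-1/2}\,\tau(u,\cdot,\cdot)=e\,\frac{\langle[u,\cdot],\cdot\rangle+G_2(\tau)}{\sqrt{1+e^2G_0(\tau)}} .$$
Here $G_k$ is a sum of graph operations with $k$ legs, finitely many for each number of vertices. It is independent of $N$, and its edges act on $\gl_r$ by the identity or by $\ad A$.
\item[(3)] Each $\lambda$-coefficient of $\tau$ is $O(N^C)$ for some $C$. Its value on $(a\otimes\Id,b\otimes\Id,c\otimes\Id)$ is a polynomial in $r$ whose degree is bounded independently of $N,a,b,c$.
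\item[(4)] Let $r=1$. If $\omega_0$, $\omega_1$ are propagators for $\rho_N$ with singular parts $\Omega\one$, $w_1$, then $Z(\omega_0,\lambda\Tr)=Z(\omega_1,\tau)$.
\end{itemize}
\end{prop}

In (4), a $K$-invariant form is $G$-invariant, so it gives a flat section. It also vanishes if one argument lies in $V_0$, because $\bigoplus V_j$ has no invariant alternating bilinear form.

\begin{prop}\label{pconv}
\begin{itemize}
\item[(1)] Graph operations converge on tempered invariant forms, and they take bounded families to bounded families.
\item[(2)] There are propagators $\omega^{(j)}$ with singular part $w_1$ for the local systems $V_j$, $j\ge1$, such that the same holds for the integral over $C_m(M)$ of each trivalent graph with propagator $\omega_1=\bigoplus_j\omega^{(j)}$.
\end{itemize}
\end{prop}

Give $\eps$ weight $1$ and $\nu$ weight $3$. A monomial of weight $k$ is $O(N^{-k/2})$.

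\begin{prop}\label{pexp}
Let $r=1$. There are tempered invariant forms $\Pi$ and $S_{ab}$ $(a,b\in\ZZ)$, independent of $N$ and $\lambda$, such that
$$\tau\sim\nu\,\Pi+\sum S_{ab}\,\eps^{2a}\nu^{2b+1}.$$
The terms of the sum have weight at least $5$, and there are finitely many of each weight. Omitting those of weight at least $k$ leaves an error $O(N^{-k/2})$. The form $\Pi$ is a nonzero multiple of $\int\{a,b\}c\,\Omega$.
\end{prop}

\subsection{The theorem from the propositions}
Take $r=1$. By Propositions~\ref{pframe} and \ref{pvertex}(4), we have to expand $Z(\omega_1,\tau)$, where $\omega_1$ is given by Proposition~\ref{pconv}(2). Since $\tau=O(N^{-3/2})$, a graph with $m$ vertices contributes $O(N^{-3m/2})$. We insert Proposition~\ref{pexp} in the finitely many graphs that matter at a given order. As $m$ is even, we obtain
$$Z(\omega_1,\tau)\sim\Theta_\infty(M)\,\nu^2+\sum_{a+3b\ge4}c_{ab}(M)\,\eps^{2a}\nu^{2b},$$
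with finitely many terms of each weight. Here $\Theta_\infty(M)$ is the two-vertex part of $Z(\omega_1,\Pi)$. By \eqref{param},
$$\frac{-2\pi i}{\eps^2}=\frac{N(1+\beta)}\beta,\qquad\frac{-2\pi i}{\nu^2}=\frac{N^3(1+\beta)^2-N(1+\beta+\beta^2)}{\beta}.$$
Expanding in $1/N$ gives (1) and (3) with $R_d\in\CC[\beta^{\pm1},(1+\beta)^{-1}]$. The series $Z(\omega_1,\tau)$ contains only positive powers of $\hbar$, so $R_d$ vanishes at $\beta=0$. Both displayed quantities are unchanged by
$$(N,\beta)\mapsto\big(-N(1+\beta),\,-\beta/(1+\beta)\big),$$
and this gives (2). \qed

\begin{remark}
The number $-2\pi i/\nu^2-1$ equals $(N-1)\big(1+N(N+1)(\beta+2+\beta^{-1})\big)$, which is the central charge of the algebra $W_N$. The proof makes no use of $W$-algebras.
\end{remark}

\section{Proof of Proposition~\ref{pvertex}}
\subsection{Stokes' theorem}\label{sec:stokes}
Let $s\in[0,1]$, and let $t$ be a variable of degree $2$. We allow $w$ and $I$ to have coefficients in $\Omega^*([0,1])[t]$, with total degrees $2$ and $3$. We use the following fact repeatedly.
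\begin{itemize}
\item[$(*)$] A graph contributes zero to $\cM$ if it is disconnected, or if $m\ge3$ and some vertex has only one neighbor.
\end{itemize}
Indeed, the integrand is then pulled back from a space of smaller dimension.

On a face where $k$ of the points collide, the integrand factors, and integration along $F_k$ merges these points into a single vertex labelled by $\cM$. Hence
\begin{equation}\label{st1}
d\,\cM(w,I)=\mathsf B[dw]-\mathsf A[dI+\cM(w,I)].
\end{equation}
Here $\mathsf A[J]$ is the graph sum with one marked vertex $J$, and $\mathsf B[w']$ is the graph sum with one marked edge $w'$. Marked factors are written first. No further signs occur: each block $\int_{x_v}I(\psi_v)$ is even, and the orientation of $F_k$ was chosen to give the sign of $\cM$ in \eqref{st1}. If $\iota$ is contraction with a complex infinitesimal rotation, then $\int_{F_m}\circ\,\iota=0$. So we may replace $dw$ by $(d+t\iota)w$.

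Now take a family of propagators, that is, a closed antisymmetric form $\omega$ on $[0,1]\times C_2(M)$ equal to $\sigma+q^*\xi$ on $[0,1]\times SM$. For a family $\tau(s)$ of flat sections, the same argument gives
\begin{equation}\label{st2}
d\,Z(\omega,\tau)=-\mathsf A_M[d\tau+\cM(\sigma,\tau)].
\end{equation}
Here $\mathsf A_M$ is the sum over connected graphs on $M$ with a marked vertex, and $\cM(\sigma,\tau)$ is computed fiberwise over $[0,1]\times M$. The $\xi$-parts of the edges between colliding points become self-loops of the marked vertex.

\begin{lemma}\label{family}
Every singular part has a propagator. Every closed family of singular parts on $[0,1]\times SM$ has a family of propagators, whose ends can be prescribed.
\end{lemma}
\begin{proof}
We argue as in \cite{CS}. Consider the forms on $C_2(M)$ whose boundary values are pulled back from the diagonal. By excision and the five lemma, this complex is quasi-isomorphic to $\Omega^*(M^2;E\boxtimes E)$, so it is acyclic. Any extension of $\sigma$ has its differential in this complex. Subtract a primitive and antisymmetrize. The same proof applies over $[0,1]$ relative to the ends.
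\end{proof}

Let $w$ be a closed antisymmetric 2-form on $[0,1]\times S^2$ with $\int_{S^2}w=\one$, and let $U\in\End\g$. For $x\in\RR^3$, let $n_1$ be the direction from $x_1$ to $x$, and $n_2$ the direction from $x$ to $x_2$. Integration along the bundle $F_3\to F_2$ defines a 1-form
$$w*_Uw=\int_xw(n_2)\,U\,w(n_1).$$
The fiber has three boundary spheres, and the one at infinity contributes nothing for degree reasons. The other two give
\begin{equation}\label{conv1}
d(w*_Uw)=[U,w].
\end{equation}
Kontsevich's involution $x\mapsto x_1+x_2-x$ reverses the orientation and exchanges $n_1$ and $n_2$. Therefore:
\begin{itemize}
\item[$(**)$] The operator $\int_x$ kills any expression symmetric in $n_1$ and $n_2$.
\end{itemize}
When $n_1$ and $n_2$ are fixed, the direction from $x_1$ to $x_2$ runs through the short arc between them. So for fixed $s$ and a 1-form $\alpha$,
\begin{equation}\label{conv2}
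\int_{S^2}(w*_Uw)\,\alpha=-\int_{S^2\times S^2}w(n_2)\,U\,w(n_1)\int_{n_1}^{n_2}\alpha .
\end{equation}
The sign is checked by taking $\alpha$ exact and using \eqref{conv1}.

\subsection{The flow of the vertex}
In this subsection $\g=\gl_R$ for any $R$. Let $u\in\g$, $U=\ad u$ and $Q_u=-\sum u^a\partial_a\Tr$. Suppose that $w|_{s=0}=\Omega\one$, and that $w^0$ is an antisymmetric 0-form on $[0,1]\times S^2$ with
\begin{equation}\label{ext}
dw^0+\iota w=w*_Uw .
\end{equation}
By $(**)$ the right side vanishes at $s=0$. Thus $w^0|_{s=0}=h\one+c$, where $c\in\Lambda^2\g$ is constant and $h$ is the linear function with $dh=-\iota\Omega$.

Consider $\cM((\Omega+th)\one,\lambda\Tr)$. The single edge vanishes by the Jacobi identity, and the double edge vanishes because $h$ is odd. By $(*)$ and $(**)$, all other graphs with legs vanish. The result is therefore a scalar $t^2\mathsf a(h)$, the \emph{anomaly}. It is an invariant quadratic form in $h$.

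\begin{lemma}\label{flow}
There is a family $I(s)=\tau(s)+t\langle\mu(s),\psi\rangle$ with $\tau(0)=\lambda\Tr$ and $\mu=\lambda^{-1}u+O(\lambda)$ such that
$$dI+\cM(w+tw^0,I)=tQ_u+t^2\kappa,\qquad\kappa=-\frac{\langle u,u\rangle}{2\lambda^2}-\frac12\tr_\g(Uc)+\mathsf a(h).$$
The family $\tau(s)$ depends only on $w$.
\end{lemma}
\begin{proof}
Let $\Delta_c=\frac12c^{ab}\partial_a\partial_b$. The Leibniz rule gives $\cM(w'+tc,e^{t\Delta_c}I)=e^{t\Delta_c}\cM(w',I)$. Take
$$I(0)=e^{t\Delta_c}\big(\lambda\Tr+t\lambda^{-1}\langle u,\psi\rangle\big).$$
By $(*)$, univalent vertices occur only in the graph with one edge. Also $\Delta_cQ_u=-\frac12\tr_\g(Uc)$. Hence $\cM$ has the required value at $s=0$.

The $ds$-part of the equation is an ordinary differential equation for $I$. We solve it order by order in $\lambda$. Let $F$ be the difference between the two sides of the equation. Then $F$ contains no $ds$, and $F(0)=0$. By \eqref{st1} and \eqref{ext},
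$$dF=t\,\mathsf B[w*_Uw]-t\,\mathsf A[Q_u]-\mathsf A[F].$$
Consider a graph in $\mathsf A[Q_u]$ with at least three vertices. By $(*)$ the marked vertex has two distinct neighbors. Integration over its position replaces it by an edge $w*_Uw$; terms with $w^0$ next to it have too small a degree to contribute. So these graphs cancel $\mathsf B[w*_Uw]$. A graph with two vertices has no $ds$-part, since it integrates a form of even degree over $S^2$. Thus $F$ satisfies a homogeneous linear differential equation, and $F=0$.
\end{proof}

The next lemma can be extracted from the work of Khoroshkin and Willwacher \cite{KW}. We include a direct proof.

\begin{lemma}\label{anomaly}
Only the theta graph contributes to the anomaly:
$$\mathsf a(h)=-\tfrac12\lambda^2R(R^2-1)\int_{S^2}h^2\Omega .$$
\end{lemma}
\begin{proof}
Since $\sum\Tr_{abc}^2=-2R(R^2-1)$, the right side is the theta term. We must show that $\mathsf a(h)\in\CC\lambda^2$.

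Let $z$ be the height and $\vartheta$ the longitude on $S^2$. Take the vertical rotation with $\iota\,d\vartheta=-2\pi$, so that $h=z/2$. For a smooth function $\chi(z)$ put
$$\Omega_\chi=(d+t\iota)(-\chi\,d\vartheta/2\pi)=d\vartheta\,d\chi/2\pi+t\chi .$$
We use forms that act by $\Omega_{\chi_\alpha}$ on the weight space $\g_\alpha$ of the diagonal torus, where $\chi_{-\alpha}(z)=-\chi_\alpha(-z)$. At $s=0$ let $\chi_0=z/2$, and let $\chi_\alpha=(z+1)/2$ for $\alpha>0$. At $s=1$ keep the values at the poles, but let $\chi_0$ be locally constant for $|z|\ge\frac12$, and let $\chi_\alpha$ be supported in $z\ge\frac12$ for $\alpha>0$. Linear interpolation of the $\chi_\alpha$ under $d+t\iota$ gives a smooth solution of \eqref{ext} with $u=0$. Lemma~\ref{flow} gives a torus invariant $I$ with $\cM=t^2\mathsf a(h)$ at $s=1$. The vector $\mu$ is diagonal and traceless.

For diagonal $v$ we claim that $\tau(s)(v,\cdot,\cdot)=\lambda\Tr(v,\cdot,\cdot)$. The derivative in $s$ is a sum of graphs with a bivalent vertex $\tau(v,\cdot,\cdot)$. By induction on the order in $\lambda$, this vertex is a scalar on each weight space. So is $w$, and $(**)$ proves the claim.

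Now let $s=1$. Each edge of nonzero weight carries a positive root upwards, and weight is conserved at the vertices. In a trivalent graph without legs, the total weight crossing a horizontal plane is zero. So all edges are diagonal, and the graph vanishes by the claim. Hence $\mathsf a(h)=-\frac12\langle\mu,\mu\rangle$.

Next take the coefficient of $t$ in $\cM$, with legs of weights $\pm\alpha$ for a simple root $\alpha$. At most one edge of nonzero weight crosses each horizontal plane, so these edges form a rising chain. The chain contains every vertex, since $\tau$ vanishes on three diagonal arguments. Any two vertices are then joined by a direction with $|z|\ge\frac12$, so every diagonal edge gives a factor $\pm t/2$. Thus there is one diagonal edge, and there are two vertices, each equal to $\lambda\Tr$. The equation says that $\lambda\alpha(\mu)\in\CC\lambda^2$. So $\mu$ is $\lambda$ times a constant vector.
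\end{proof}

\subsection{The path to the highest weight form}
Return to $\g=\gl_N\otimes\gl_r$. On $V_j$, let $(j-H)^{-1}$ be zero on the highest weight line, and define a $K$-invariant 1-form in the moving frame by
$$\varpi=\frac1{4\pi i}\big(\theta^+L_+(j-H)^{-1}+\theta^-(j-H)^{-1}L_-\big).$$
The involution $T^*$ exchanges the two terms with a minus sign. The differential in the moving frame is $d+[\theta,\cdot]$, and $L_-L_+=(j-H)(j+H+1)$. It follows that $d\varpi=w_1-\Omega\one$. We take
$$w=\Omega\one+d(s\varpi),$$
acting by the identity on $\gl_r$. Lemma~\ref{flow} with $u=0$, $\iota=0$, $w^0=0$ gives an invariant family with
\begin{equation}\label{mc}
d\tau+\cM(w,\tau)=0 .
\end{equation}
Put $\tau=\tau(1)$. This proves (1). Each coefficient of $\tau$ is a finite sum of integrals of contractions of $\Tr$ and $w$. The norms of these tensors are polynomial in $N$, and each closed loop of $\gl_r$-indices gives a factor $r$. This proves (3).

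For (4), regard $w$ as a family $\sigma$ of singular parts on $M$, and use Lemma~\ref{family} and \eqref{st2}. The multiplication $G\times K\to G$ pulls $\theta$ back to $k^{-1}dk+{\rm Ad}_{k^{-1}}\theta$. So over the frame bundle $\Gamma\backslash G$ we have $\sigma=\exp(\sum_a\theta^a\iota_a)w$, where the $\iota_a$ are the contractions with a basis of rotations. The operator $\exp(\sum\theta^a\iota_a)$ is multiplicative and does not change integrals over $F_m$. Thus $\cM(\sigma,\tau)=\cM(w,\tau)$, and (4) follows from \eqref{mc}.

\subsection{The Ward identities}
Let $u$ belong to $\Id\otimes\fsl_r$ or to $\fsl_2\otimes\Id$. In the first case put $\iota=0$. In the second let $\iota$ be contraction with the vector field of $u\in\fsl_2={\rm Lie}(K)\otimes\CC$. Invariance gives $d\iota w=[U,w]$. By \eqref{conv1}, the antisymmetric 1-form
$$\gamma=\iota w-w*_Uw$$
is closed. On $V_j\otimes\gl_r$, take the primitive of $-\gamma$ whose value at $(1,n)$ is
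\begin{equation}\label{prim}
-(2j+1)\int_{p\in S^2}\Big(\int_{-p}^n\gamma|_{s=1}\Big)P_j(p)\,\Omega(p),
\end{equation}
and let $w^0$ be its antisymmetric part. It satisfies \eqref{ext}. It is independent of $N$, and it is linear and equivariant in $u$.

\begin{lemma}
The form $w^0|_{s=1}$ is concentrated.
\end{lemma}
\begin{proof}
The operator $P_j(n_2)UP_j(n_1)$ is exponentially small unless $n_1$ and $n_2$ are close. In that case both are close to every point of the arc between them. Hence $\gamma|_{s=1}$ is concentrated. In \eqref{prim}, integrate from $-p$ to $n$ along the meridian leading to $p$. Up to $O(j^{-\infty})$, only the points of this path within $\delta$ of $p$ contribute. If there are such points, then they and $p$ lie within $\delta$ of $n$. So \eqref{prim} is concentrated. The transpose of $P_j(p)$ is $P_j(-p)$, so antisymmetrization preserves this property.
\end{proof}

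\begin{lemma}\label{trace}
Up to $O(j^{-\infty})$, the trace of $Uc$ on $V_j\otimes\gl_r$ is
$$-\frac{2r\tr A^2}{4\pi i}\quad\text{for }u=\Id\otimes A,\qquad-\frac{r^2}{4\pi i}\Big(j^2+j+\frac16\Big)\quad\text{for }u=H\otimes\Id .$$
\end{lemma}
\begin{proof}
The factor $\gl_r$ contributes $\tr(\ad A)^2=2r\tr A^2$ or $r^2$, and we omit it. In the first case we then have $U=1$. In the second we sum over $u=H_a$, where $a$ runs through an orthonormal basis of $\RR^3$. This triples the answer.

Represent $p$ and a variable point of $S^2$ by the spinors $(1,0)$ and $(1,z)$. Then
$$\alpha_p=\frac{z\,d\bar z-\bar z\,dz}{4\pi i(1+|z|^2)}$$
is a primitive of $\Omega$ away from $-p$. The constant $c$ is the mean of $w^0|_{s=0}$, and $\tr(U(w*_Uw))=0$ by $(**)$. Antisymmetrization does not change the mean of $\tr(Uw^0)$. Integration by parts in \eqref{prim} therefore gives
\begin{equation}\label{three}
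\tr(Uc)=-\int_{S^2}\tr(U\iota\varpi)\,\Omega+(2j+1)\,\EE_p\int_{S^2}\tr\big(U\gamma|_{s=1}P_j(p)\big)\alpha_p ,
\end{equation}
where $\EE$ denotes the mean over independent uniform points of $S^2$. There are three contributions, and the first two occur only in the second case.

(i) We have $\sum_aH_a\otimes H_a=H\otimes H+\frac12(L_+\otimes L_-+L_-\otimes L_+)$. So the first term of \eqref{three} is
$$-\frac1{4\pi i}\sum_{m=-j}^{j-1}(j+m+1)=-\frac{j(2j+1)}{4\pi i}.$$

(ii) Let $y=(1+|z|^2)^{-1}$, which is uniformly distributed on $[0,1]$. At the point $n$ with coordinate $z$ we have $\sum_a\tr(H_aP_j(n)P_j(p))H_a=jy^{2j}(H+zL_-)$. The vector field of $H+zL_-$ at $n$ is $\bar z(1+|z|^2)\partial_{\bar z}$. Since $(\iota\Omega)\alpha_p=-(\iota\alpha_p)\Omega$, the part $\iota w_1$ of $\gamma$ contributes
$$-\frac{j(2j+1)^2}{4\pi i}\int_0^1y^{2j-1}(1-y)\,dy=-\frac{j+\frac12}{4\pi i}.$$

(iii) Using unit spinors, put $\zeta=\langle p|n_2\rangle\langle n_2|n_1\rangle\langle n_1|p\rangle$ and $y=|\langle p|n_1\rangle|^2$. The formula for the area of a spherical triangle gives $2\pi\int_{n_1}^{n_2}\alpha_p=\arg\zeta=\arg(1+\bar z_2z_1)$. By \eqref{conv2}, the convolution contributes
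$$\frac{(2j+1)^3}{2\pi}\,\EE\big[\tr\big(UP_j(n_2)UP_j(n_1)P_j(p)\big)\arg\zeta\big].$$
The trace is $\zeta^{2j}$ in the first case and $j^2(2y\zeta^{2j-1}-\zeta^{2j})$ in the second. We claim that, for $l=0,1$,
$$\EE[\zeta^ky^l\arg\zeta]=\frac{i}{2(k+1)(k+l+1)^2}+O(2^{-k/2}).$$
Write $\arg\zeta=-i\log(1+\bar z_2z_1)+i\log|1+\bar z_2z_1|$. Where $|z_1z_2|<1$, averaging over $\arg z_2$ kills the first term. Elsewhere $|\zeta|\le2^{-1/2}$. Next,
$$\log|1+\bar z_2z_1|=\log|\langle n_2|n_1\rangle|-\log|\langle p|n_2\rangle|-\tfrac12\log y .$$
The exchange of $p$ and $n_1$, followed by a reflection, preserves $\zeta$ and $y$. So the first two logarithms cancel in the mean. The mean of $\zeta^k$ over $n_2$ is $y^k/(k+1)$, and the claim follows. The contribution is thus $-1/4\pi i$ in the first case and $-j(j+1)/4\pi i$ in the second.

In the second case the three contributions add up to $-(3j^2+3j+\frac12)/4\pi i$.
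\end{proof}

We may add a constant $c_jU$ to $w^0$ on $V_j\otimes\gl_r$, for any sequence $c_j=O(j^{-\infty})$. We do this so that $\tr_\g(Uc)$ is exactly the sum over $0\le j<N$ of the expressions in Lemma~\ref{trace}. (For $u=H\otimes\Id$, the term $j=0$ is placed on $V_1$.)

For $u=\Id\otimes A$ we have $h=0$. For $u=H\otimes\Id$, the function $h$ is the height divided by $-4\pi i$. Use Lemma~\ref{anomaly} with $R=Nr$, and recall that $\beta=-\lambda^2/2\pi i$. In the two cases we find that $-2\lambda^2\kappa$ equals $N(1+r\beta)$ and
$$\frac r{12}\Big((N^3-N)+r\beta(2N^3-N)+\beta^2N(N^2r^2-1)\Big).$$
In both cases $-2\kappa=e^{-2}$.

The vector $\mu(1)$ is linear and equivariant in $u$, so $\mu(1)=m\langle u,u\rangle^{-1/2}u$ for a scalar series $m$. At $s=1$, the coefficients of $t$ and $t^2$ in Lemma~\ref{flow} read
$$m\langle u,u\rangle^{-1/2}\,\tau(u,\cdot,\cdot)=\langle[u,\cdot],\cdot\rangle+G_2(\tau),\qquad m^2=e^{-2}+G_0(\tau).$$
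Here $G_2$ and $G_0$ collect the graphs with vertices $\tau$ and with one and two edges $w^0$, respectively. All their other edges are $w_1$. This proves (2). \qed

\section{Proof of Proposition~\ref{pconv}}
\subsection{Graphs in $\RR^3$}
Fix a graph. Constants in this section may depend on it.

\begin{lemma}\label{force}
There is $c_0>0$ with the following property. Place the vertices at distinct points of $\RR^3$, and give the edges weights $j_e\ge0$ with maximum $j$. Let $n_{v,e}$ be the direction in which $e$ arrives at $v$. Then $|\sum_{e\ni v}j_en_{v,e}|\ge c_0j$ for some vertex $v$.
\end{lemma}
\begin{proof}
A bounded number of thin bands cannot cover $S^2$. So there is a unit vector $k$ with $|k\cdot n_{v,e}|\ge c_1$ for all edges, where $c_1>0$ depends only on their number. Take a plane orthogonal to $k$ that misses the vertices and crosses an edge of weight $j$. Add up $k\cdot\sum_ej_en_{v,e}$ over the vertices above the plane. The edges above the plane cancel, and each crossing edge contributes at least $c_1j_e$.
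\end{proof}

Fix the spins $j_e$ of the edges, and let $j$ be the largest. Let $\delta>0$ be small. The terms in which some leg has spin greater than $\delta j$ have a sum that is polynomially bounded in the spins of the legs. It suffices to show that every other term is $O(j^{-\infty})$, uniformly on $F_m$.

Insert the resolution of the identity \eqref{coh} at both ends of each edge with $j_e\ge\delta j$. We neglect polynomial factors and terms that are $O(j^{-\infty})$. By concentration, such an edge then supplies to its vertex $v$ a unit vector $a_e$ in the image of $P_{j_e}(p_e)$, where $p_e$ is within $\delta$ of $n_{v,e}$. For a unit vector $k$ and $x>0$,
$$\|e^{-xH_k}a_e\|=(\cosh x-k\cdot p_e\sinh x)^{j_e}\le\exp\big(j_e(-x\,k\cdot p_e+x^2/2)\big).$$
On the legs and the remaining edges, $e^{-xH_k}$ has norm at most $e^{x\delta j}$.

Take the vertex given by Lemma~\ref{force}, and let $k$ be the direction of $\sum j_en_{v,e}$. The form at this vertex is $G$-invariant, so we may apply $e^{-xH_k}$ to its three arguments. Its value is therefore at most a polynomial in $j$ times
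$$\exp\big(j(-x(c_0-C\delta)+3x^2/2)\big).$$
This decays exponentially if $\delta$ and $x$ are small. All estimates are uniform for bounded families of vertices, so (1) follows.

\subsection{Graphs in $M$}
We identify $G/U(1)\times[0,\infty)$ with $C_2(\HH^3)$ by
$$(g,\varrho)\mapsto(ge^{-\varrho H/2}o,\ ge^{\varrho H/2}o).$$
The pull-back of $w_1$ is a closed, antisymmetric, $G$-invariant form on $C_2(\HH^3)$. Give the fiber $V_j$ over $go$ the Hermitian norm transported by $g$. In the resulting unitary frames at the two points, this form is
$$(2j+1)\,e^{-j\varrho}P_j\,\frac{\theta^+\theta^-}{2\pi i},$$
where $P_j$ is the highest weight projector for the direction of the geodesic.

Let $2\varrho_0$ be smaller than the injectivity radius. Let $\chi(\varrho)$ be a cut-off function equal to $1$ for $\varrho\le\varrho_0$ and to $0$ for $\varrho\ge2\varrho_0$. Then $\chi w_1$ descends to $C_2(M)$. Its differential $k_j$ is a smooth closed 3-form on $M^2$, of norm $O(je^{-j\varrho_0})$.

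We claim that $k_j$ has an exponentially small smooth primitive. Let $\mathsf h$ and $\mathsf k$ be the integral operators with kernels $\chi w_1$ and $k_j$, acting in the first variable of $M^2$. With suitable signs, Stokes' theorem gives $d\mathsf h+\mathsf hd=1-\mathsf k$. The singularity $\varrho^{-2}$ is integrable, so $\mathsf h$ has norm $O(j)$ on bounded forms. For large $j$, the operator $\mathsf k$ has norm less than $\frac12$. It commutes with $d$ and is smoothing in the first variable. So $\mathsf h(1-\mathsf k)^{-1}k_j$ is the required primitive. For the finitely many other $j$, a primitive exists by acyclicity.

Subtracting the antisymmetrized primitive from $\chi w_1$ gives $\omega^{(j)}$. Now fix a graph and the spins of its edges, with maximum $j$. Up to exponentially small terms, each edge of spin at least $\delta j$ carries $\chi w_1$, is not a self-loop, and has length at most $\delta$. Consider the subgraph formed by these edges, and its component containing an edge of spin $j$. It lies in a ball of radius $m\delta$. In normal coordinates and radially parallel frames, its edge directions differ from the Euclidean ones by $O(\delta)$. The preceding argument applies to this component, with the other edges treated as legs. This proves (2). \qed

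\section{Proof of Proposition~\ref{pexp}}
We first take $r\ge4$, and return to $r=1$ at the end.

\subsection{The equations}\label{sec:eq}
Let $\Op:C^\infty(S^2)\to\gl_N$ be the Toeplitz quantization. It is $K$-equivariant and surjective, and $\tr\Op(a)=N\int a\,\Omega$. By \cite{BMS}, there is a constant $c_2\neq0$ such that, in operator norm,
\begin{align*}
\Op(a)\Op(b)&=\Op(ab)+O(N^{-1}),\\
N[\Op(a),\Op(b)]&=c_2\Op(\{a,b\})+O(N^{-1}).
\end{align*}
By the Banach--Steinhaus theorem, the errors are controlled by fixed $C^k$ norms of $a$ and $b$. We embed $V_j$ in $\gl_N$ by the positive multiple of $\Op$ that is isometric. Put $X_0(a,b,c)=\int abc\,\Omega$. Then
\begin{equation}\label{toep}
\begin{aligned}
\tr(abc)&=N^{-1/2}X_0(a,b,c)+O(N^{-3/2}),\\
r^{-1/2}\tr([a,b]c)&=N^{-3/2}\,\Pi(a,b,c)+O(N^{-5/2}),
\end{aligned}
\end{equation}
where $\Pi=c_2r^{-1/2}\int\{a,b\}c\,\Omega$. For spins below a small power of $N$ this follows from the estimates above. For larger spins it is trivial, because tempered bounds absorb powers of $N$.

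Let $A,B,C$ be traceless and let $\hat1=\Id/\sqrt r$. By invariant theory,
\begin{align*}
\tau(aA,bB,cC)&=X(a,b,c)\tr(ABC)-X(a,c,b)\tr(ACB),\\
\tau(aA,bB,c\hat1)&=Y(a,b,c)\tr(AB),\qquad\tau(a\hat1,b\hat1,c\hat1)=S(a,b,c),
\end{align*}
and these components determine $\tau$. The form $X$ is cyclic, $Y$ is alternating in $a,b$, and $S$ is alternating. Write $X(a,b)$ and $S(a,b)$ for the associated products, and $\langle Y_ca,b\rangle=Y(a,b,c)$.

Since $r\ge4$, the products of traces of four traceless matrices are linearly independent. The Jacobi expression of $\tau$ therefore has the following components:
\begin{align*}
\tr(ABCD)&:\quad\langle X(a,b),X(c,d)\rangle-\langle X(b,c),X(d,a)\rangle,\\
\tr(ABC),\ \text{leg }d\hat1&:\quad X(Y_da,b,c)+X(a,Y_db,c)+X(a,b,Y_dc),\\
\tr(AB),\ \text{legs }c\hat1,d\hat1&:\quad[Y_c,Y_d]-Y_{S(c,d)} .
\end{align*}
We need one more. Let $J=(J_1,J_2,J_3)$ be the orthonormal basis of $V_1$ given by the coordinates, and put $\varphi=X(J)$. The coefficient of $\tr(AB)\tr(CD)$ on the functions $(J_1,J_2,J_1,J_2)$ is $Y(J)^2-4\varphi^2/r$.

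Now write
$$X=\eps X_0+X',\qquad Y=\nu\Pi+Y',\qquad S=\nu\Pi+S'.$$
Let $\hb$ be the Hochschild coboundary of $C^\infty(S^2)$. On $Y$ it acts in the first two arguments. Put
$$\ell(Y,S)(c,d)=[Y_c,\Pi_d]+[\Pi_c,Y_d]-Y_{\Pi(c,d)}-\Pi_{S(c,d)},$$
and define linear operators, independent of $N$, by
$$\cL_1X=\big(\hb X,\ X(1,1,1),\ X(J)\big),\qquad\cL_2(Y,S)=\big(\hb Y,\ \ell(Y,S),\ Y(J)\big).$$
Parts (1) and (2) of Proposition~\ref{pvertex} give
\begin{align}
\cL_1X'&=\big(\eps^{-1}(X'\cdot X'+\Lambda_0),\ \eps\Psi_1,\ \varphi\big),\label{e1}\\
\cL_2(Y',S')&=\big(\eps^{-1}(X'\cdot Y+\Lambda_1),\ \nu^{-1}(Y'\cdot Y'+Y'\cdot S'+\Lambda_2),\ \nu\Psi_2\big),\label{e2}\\
4\varphi^2/r&=Y(J)^2+\Lambda_3 .\label{e3}
\end{align}
The notation is as follows.
\begin{itemize}
\item A dot denotes a sum of contractions along one argument.
\item Each $\Lambda_i$ is a sum of graph operations applied to $\tau$, with at least four vertices. By $(*)$, the four legs are at distinct vertices. Thus each graph of $\Lambda_1$ has at least one vertex of type $Y$ or $S$, and each graph of $\Lambda_2$ has at least two.
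\item The scalars $\Psi_1$ and $\Psi_2$ come from expanding the square root in the two Ward identities. Each of their terms contains $\tau$ at least twice. We evaluate the first identity on three constant skew-symmetric matrices, and the second on $J_1A$ and $J_2A$.
\end{itemize}

The part of $\Lambda_3$ with four vertices $X_0$ vanishes. Indeed, by $(*)$ the graph is a square, and its matrix factor is $\tr(\ad A\ad B\ad C\ad D)$ with the four matrices in some order. The coefficient of $\tr(AB)\tr(CD)$ in this factor is $2$ for every order. So the total coefficient is alternating in the four functions, and it is zero on $(J_1,J_2,J_1,J_2)$.

\subsection{The linear estimate}
\begin{lemma}\label{linear}
Let $\cL$ be $\cL_1$ or $\cL_2$, acting on tempered invariant forms with the symmetries above.
\begin{itemize}
\item[(1)] A family whose image under $\cL$ is bounded is itself bounded. In particular $\cL$ is injective.
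\item[(2)] Let $\cL^{-1}$ be any linear left inverse, and let $\mathcal D$ be a finite dimensional subspace of the target. Then $\cL^{-1}$ takes bounded subsets of ${\rm Im}\,\cL+\mathcal D$ to bounded sets.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Bounded families are the equicontinuous families of multilinear forms on $C^\infty(S^2)$. By Connes \cite[II, Theorem~46]{Con}, the continuous cyclic cohomology in degree $k$ of the smooth functions on a closed manifold is the sum of the space of closed $k$-dimensional currents and the homology groups $H_{k-2},H_{k-4},\dots$. For $S^2$ this has three consequences. The cyclic 1-cocycles are the forms $\int y\{a,b\}\Omega$ with $y$ a distribution. The cohomology in degree 2 has the basis $X_0,\Pi$. The cohomology in degree 3 vanishes.

The classes in degree 2 are detected by $1\otimes1\otimes1$ and by the alternation of $J_1\otimes J_2\otimes J_3$. So the coboundaries in degrees 2 and 3 are weakly closed. By the closed range theorem, the corresponding boundary maps between Fr\'echet spaces of cyclic chains are open onto their images. The Hahn--Banach theorem then shows that a family of cyclic 1- or 2-cochains with bounded coboundaries is bounded modulo cocycles. Averaging over $K$ makes this decomposition equivariant.

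There is no nonzero invariant cyclic 1-cochain. So the invariant 2-cocycles are the combinations of $X_0$ and $\Pi$. Their coefficients are controlled by $X(1,1,1)$ and $X(J)$. This proves (1) for $\cL_1$.

For $\cL_2$, apply the decomposition to the cochains $(1+j)^{-C}Y(\cdot,\cdot,c)$, where $c$ runs through orthonormal bases of the $V_j$. After subtracting a bounded family, we may assume that $Y_c=y_j\Pi_c$ for $c\in V_j$, with scalars $y_j$. A function $c$ of mean zero is recovered, without loss in norm, from the restriction of $\Pi_c$ to $V_1$. So the bound on $\ell(Y,S)$ says that the form given on $V_{j_1}\otimes V_{j_2}\otimes V_{j_3}$ by
$$S-(y_{j_1}+y_{j_2}-y_{j_3})\Pi$$
is bounded. Compare the spins $(1,j,j)$ and $(j,j,1)$. Since $S$ is cyclic, $y_j-y_1$ is polynomially bounded. The value $Y(J)$ controls $y_1$. Hence $Y$ and $S$ are bounded.

(2) We may assume that $\mathcal D\cap{\rm Im}\,\cL=0$. Let $\cL X_i+D_i$ be bounded, with $D_i\in\mathcal D$. By (1), it suffices to bound $D_i$. Suppose that $|D_i|\to\infty$. Then $X_i/|D_i|$ is bounded by (1), so a subsequence converges spin by spin to a tempered form $X$. Each component of $\cL X$ involves finitely many components of $X$. Thus $\cL X$ is a nonzero element of $\mathcal D$, which is a contradiction.
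\end{proof}

\subsection{The leading terms}
\begin{lemma}\label{lead}
We have $X'=O(N^{-3/2})$ and $Y',S'=O(N^{-5/2})$.
\end{lemma}
\begin{proof}
Let the subscript $[L]$ denote the coefficient of $\lambda^{2L+1}$. The case $L=0$ is \eqref{toep}. Assume the bounds for all orders below $L$. At order $L$, the terms $\Lambda_i$ and $\Psi_i$ involve only lower coefficients of $\tau$. By Proposition~\ref{pconv} and the vanishing of the square, their relevant coefficients satisfy
$$\Psi_i=O(N^{-1}),\quad\Lambda_0=O(N^{-2}),\quad\Lambda_1,\Lambda_3=O(N^{-3}),\quad\Lambda_2=O(N^{-4}).$$
The last component of \eqref{e2} gives $Y_{[L]}(J)=O(N^{-3/2})$. By \eqref{toep}, $\varphi_{[0]}$ has exact order $N^{-3/2}$. So \eqref{e3} gives $\varphi_{[L]}=O(N^{-3/2})$.

By Proposition~\ref{pvertex}(3), $X'_{[L]}=O(N^p)$ for some $p$. On the right side of \eqref{e1}, apart from $\varphi$, this coefficient occurs only multiplied by $N^{1/2}X'_{[0]}=O(N^{-1})$. Lemma~\ref{linear} gives
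$$X'_{[L]}=O(N^{p-1})+O(N^{-3/2}).$$
Finitely many repetitions give $X'_{[L]}=O(N^{-3/2})$. In the same way, \eqref{e2} improves a bound $O(N^p)$ for $(Y'_{[L]},S'_{[L]})$ to $O(N^{p-1})+O(N^{-5/2})$.
\end{proof}

\subsection{The expansion}
Give $\varphi$ weight $3$. By a \emph{polynomial} we mean a finite combination of monomials $\eps^a\nu^b\varphi^c$, with $a,b\in\ZZ$ and $c\ge0$, whose coefficients are tempered forms independent of $N$ and $\lambda$.

We claim that, for each odd $k\ge3$, polynomials approximate $X'$ up to $O(N^{-k/2})$ and $Y',S'$ up to $O(N^{-k/2-1})$. Their weights are at least $3$ for $X'$ and at least $5$ for $Y',S'$. For $k=3$ this is Lemma~\ref{lead}, with zero polynomials.

Assume the claim for $k$. Since $\tau=O(N^{-1/2})$, we may discard the terms of \eqref{e1} and \eqref{e2} that contain $\tau$ more than $k+6$ times. Substitute the approximations in the finitely many remaining terms of \eqref{e1}, keeping $\varphi$ as a variable. In each term, the error in one vertex is multiplied by $O(N^{-1})$. So $\cL_1X'$ is a polynomial of weights at least $3$, up to $O(N^{-k/2-1})$. Apply a left inverse of $\cL_1$. By Lemma~\ref{linear}(2), this approximates $X'$ up to $O(N^{-k/2-1})$.

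Now all vertices are known up to $O(N^{-k/2-1})$. In \eqref{e2} the errors are again multiplied by $O(N^{-1})$. For $\nu^{-1}\Lambda_2$ this uses the presence of two vertices of type $Y$ or $S$. We obtain $Y'$ and $S'$ up to $O(N^{-k/2-2})$, with weights at least $5$. This proves the claim.

Next we use three orthogonal involutions of $\gl_r=\fsl_r\oplus\CC\hat1$, namely
$$A\mapsto-A\ \text{ on }\fsl_r,\qquad\hat1\mapsto-\hat1,\qquad A\mapsto-A^{\sf T}\ \text{ on }\fsl_r,$$
each extended by the identity on the other summand. They commute with the edges of all our graph operations. Equations \eqref{e1}--\eqref{e3} are equivariant if we also send $(\eps,\nu,\varphi)$ to
$$(-\eps,\nu,-\varphi),\qquad(\eps,-\nu,\varphi),\qquad(\eps,\nu,-\varphi),$$
respectively. Choose equivariant left inverses by averaging. Then the polynomials for $S$ are even in $\eps$ and $\varphi$, and odd in $\nu$. The polynomials for the right side of \eqref{e3} are even in all three variables.

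The weight 3 part of $X'$ contains only $\eps^3$ and $\varphi$. Hence \eqref{e3} becomes
$$\varphi^2\sim c_3\nu^2+c_4\eps^6+(\text{even monomials of weight at least }8).$$
Repeated substitution removes $\varphi$ from $S$ up to any given weight. We have shown that
\begin{equation}\label{Sexp}
S\sim\nu\,\Pi+\sum S_{ab}(r)\,\eps^{2a}\nu^{2b+1}\qquad(r\ge4),
\end{equation}
with weights at least 5 in the sum. The recursion has the same form for every $r$. So in each weight the exponents lie in a finite set independent of $r$.

It remains to pass to $r=1$. Each $\lambda$-coefficient of $r^{3/2}S$ is a polynomial in $r$ of degree bounded independently of $N$, by Proposition~\ref{pvertex}(3). The same holds for the monomials in $\eps$ and $\nu$. Distinct monomials of weight $k$ begin with distinct powers of $\lambda$, with coefficient $N^{-k/2}(1+O(N^{-2}))$.

Order the terms of \eqref{Sexp} by weight, and then by this power of $\lambda$. Each $r^{3/2}S_{ab}(r)$ is the limit of $N^{k/2}$ times one $\lambda$-coefficient of the remainder left by the earlier terms. By induction it is a limit of polynomials in $r$ of bounded degree, so it is a polynomial. Each $\lambda$-coefficient of an error term in \eqref{Sexp}, multiplied by $r^{3/2}$, is now a polynomial in $r$ of bounded degree. Lagrange interpolation from finitely many integers $r\ge4$ carries its estimate to $r=1$, where $S=\tau$. \qed

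\section{A framing correction}
We prove Proposition~\ref{pframe}. After a homotopy, $f$ is orthonormal for the hyperbolic metric. Let $\mathcal A$ be a complex connection on the frame bundle $\Gamma\backslash G$, and let $\mathcal A^0$ be its $H$-component. The form
$$\Omega_{\mathcal A}=-\frac{d\mathcal A^0}{4\pi i}$$
descends to $SM$, and $\Omega_{\mathcal A}\one$ is a singular part. The trivial connection of $f$ gives $p_f^*\Omega$. The flat connection $\theta$ gives $\theta^+\theta^-/2\pi i=\Omega$.

Join these two by a connection $\mathcal A$ over $[0,1]\times M$, and use Lemma~\ref{family} and \eqref{st2} with $\tau=\lambda\Tr$. The form $\Omega_{\mathcal A}$ is the image of the equivariant form $\Omega+th$ under the Cartan homomorphism, which commutes with fiber integration. So by Lemma~\ref{anomaly}, only the theta graph contributes to $\cM(\Omega_{\mathcal A}\one,\lambda\Tr)$. As in \cite{BC1},
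$$\int_{S^2}\Omega_{\mathcal A}^3=\frac14p_1(\mathcal A),\qquad p_1(\mathcal A)=-\frac1{2\pi^2}\tr_{\CC^2}F_{\mathcal A}^2 .$$
These identities are polynomial in $\mathcal A$ and $d\mathcal A$, so they hold for complex connections. Since $\sum\Tr_{abc}^2=-2(N^3-N)$, we get
$$Z(\omega_0,\lambda\Tr)-Z(M,f,\rho_N)=-\frac{N^3-N}{24}\,\hbar\int_{[0,1]\times M}p_1(\mathcal A).$$

It remains to identify the integral with $\cs(M,f)$. Write $\theta=\theta'+\theta''$, where the skew-Hermitian part $\theta'$ is the Levi-Civita connection and the Hermitian part $\theta''$ is the solder form. We go first from the trivial connection to $\theta'$. Let $W$ bound $M$, with a metric that is a product near the boundary. This first path contributes $\int_Wp_1-p_1(W,f)$. The signature theorem $\Sign W=\frac13\int_Wp_1-\eta(M)$ of \cite{APS} turns it into $3\eta(M)-{\rm def}(f)$.

We then follow $\theta'+s\theta''$, whose curvature is $ds\,\theta''+(s^2-1)\theta''^2$. This contributes $\frac2{3\pi^2}\int_M\tr\theta''^3$. On the standard oriented frame at $o$, the form $2\theta''$ takes the values $\sigma_1,-\sigma_2,\sigma_3$, where the $\sigma_a$ are the Pauli matrices. Hence $\tr\theta''^3$ is $-\frac{3i}2$ times the volume form, and the second path contributes $-i\vol(M)/\pi^2$. This proves Proposition~\ref{pframe}, and with it Theorem~\ref{main}. \qed

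\end{document}
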